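\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6.6in,9.6in}]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rsp}{rsp}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\diag}{diag}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\Rank}{\mathrm{Rank}}

\title{Three slices suffice:\\ from finite time series to the hardness of tensor rank}
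\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that deciding the rank of a $p\times p\times 3$ tensor is as hard as solving arbitrary polynomial equations, over every field with at least twelve elements. The problem is thus NP-hard over $\Q$, $\R$ and $\C$, and $\exists\R$-complete over $\R$. The hard tensors consist of three samples of the impulse response of a linear system that these samples fail to identify.
\end{abstract}

\section{Introduction}

\noindent\emph{Background.}
The rank of a three-way tensor is the least number of rank-one tensors that add up to it. It measures the number of multiplications needed to evaluate a family of bilinear forms, one form for each matrix slice of the tensor \cite{BCS}. For one slice it is the matrix rank. For two slices, Grigoriev \cite{Grigoriev} and Ja'Ja' \cite{JaJa} expressed it through the Kronecker form of a matrix pencil, which gives a polynomial-time algorithm.

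If the number of slices is unrestricted, the problem is hard. H{\aa}stad \cite{Hastad} proved that it is NP-complete over finite fields and NP-hard over $\Q$, and Hillar and Lim \cite{HillarLim} extended NP-hardness to $\R$ and $\C$. Shitov \cite{Shitov} and Schaefer and \v{S}tefankovi\v{c} \cite{SS18} showed that it is equivalent to solving polynomial equations over the field in question. Even approximating the rank is NP-hard \cite{Swernofsky}.

In all these reductions the number of slices grows with the input. For a fixed number of slices there are lower bounds on the rank, starting with Strassen's bound for three slices \cite{Strassen}, and there are algorithms for generic inputs \cite{Koiran}. To our knowledge, however, neither a polynomial-time algorithm nor a hardness proof has been available for any fixed number of slices greater than two.\medskip

\noindent\emph{Contributions.}
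We show that the full difficulty of tensor rank is present with three slices. Our approach is to read the slices as a short time series. The contributions are the following.
\begin{itemize}
\item We introduce a class of impulse responses of length three whose smallest explaining systems form a static output feedback family $A+UYW$, with $Y$ arbitrary (Theorem~\ref{t:family}).
\item We prove that the rank of such a response, viewed as a tensor, equals the minimal number of states exactly when the family contains a diagonalizable matrix (Theorem~\ref{t:rank}).
\item We build a family in which diagonalizability expresses any given system of quadratic equations, using only twelve distinct eigenvalues (Theorem~\ref{t:encode}).
\item We deduce that the rank problem for three slices is polynomial-time equivalent to solving polynomial equations (Theorem~\ref{t:main} and Corollary~\ref{c:fields}).
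\item We classify all tensor formats with two unbounded dimensions. Over $\C$, rank is tractable if the remaining dimensions have product at most two, and NP-hard otherwise (Corollary~\ref{c:formats}).
\end{itemize}

\noindent\emph{Relation with previous results.}
The viewpoint of explaining systems comes from the work of Camlibel and Rapisarda \cite{CR} on informativity for system identification. They read the minimal order of a system explaining finite data off the ranks of Hankel matrices. When the data are too poor, they construct other explaining systems in two ways \cite[Sect.~9]{CR}. One is to replace $A$ by $A+\zeta\xi$, where the direction $\zeta$ is hidden from the output for as long as the lag permits and $\xi$ comes from an annihilator of the recorded states and inputs. The other is to attach states that increase the lag. In \cite{CR} these constructions prove that certain data do not identify the system. We choose non-informative data on purpose, and store the unknowns of a polynomial system in the ambiguity that remains. Our construction resembles theirs in that the matrix $UYW$ is a sum of perturbations $\zeta\xi$, and we attach states to obtain lags long enough to exclude all other tensor decompositions. Theorem~\ref{t:family} taken alone is an instance of classical partial realization theory \cite{Kalman,Tether}.

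Our lower bound on the rank is Strassen's \cite{Strassen}, in the matrix form due to Ottaviani \cite{Ottaviani}. When a bound of this kind is attained, the kernel of the matrix constrains the terms of a decomposition. This principle underlies the algorithms of \cite{OO,KMW}, and a related rigidity of commuting extensions is used in \cite{Koiran}. Those works recover the decomposition of a generic tensor. Here the principle only forces the terms to come from a linear system, and the hard choice among such systems is left open.

The encoding uses two further classical devices. A commutation relation can be expressed by four subspaces, as in Gelfand and Ponomarev \cite{GP}. A Jordan chain between a signal generator and an output is absent when regulator equations of the type studied by Francis \cite{Francis} are solvable. Pole placement by static output feedback is known to be NP-hard \cite{Fu}. We do not use that result, since a rank question does not prescribe the poles.\medskip

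\noindent\emph{Structure of the paper.}
Section~\ref{s:notation} fixes the notation and Section~\ref{s:problem} states the problem. The results are collected in Section~\ref{s:main} and illustrated in Section~\ref{s:example}. The remaining sections contain the proofs. Section~\ref{s:family} describes the explaining systems, Section~\ref{s:decomp} relates them to tensor decompositions, and Section~\ref{s:encode} gives the encoding and completes the proof of the main theorem. Section~\ref{s:conc} lists open questions.

\section{Notation and preliminaries}\label{s:notation}

\subsection{Fields and matrices}
Throughout, $\E\subseteq\F$ are fields. Instances have entries in $\E$, and solutions are sought over $\F$. Whenever running time is mentioned, $\E$ is $\Q$ or a fixed finite field.

We write $[i,j]=\{i,i+1,\dots,j\}$. The image, kernel and row space of a matrix $X$, taken over $\F$, are $\im X$, $\ker X$ and $\rsp X$. The symbol $\col$ stacks matrices vertically and $\diag$ forms a block diagonal matrix. An $n\times n$ matrix is \emph{diagonalizable over $\F$} if $\F^n$ has a basis of its eigenvectors.

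We use the uniqueness of full-rank factorizations: if $\Omega\Gamma=\hat\Omega\hat\Gamma$ has rank $n$ and both products have inner dimension $n$, then $\hat\Omega=\Omega T$ and $\hat\Gamma=T^{-1}\Gamma$ for a nonsingular $T$.

\subsection{Tensors}
A \emph{tensor with $d$ slices} is a tuple $M=(M_0,\dots,M_{d-1})$ of $p\times m$ matrices. Its rank $\rank_\F M$ is the least $r$ such that
\begin{equation}\label{e:decomp}
M_t=\sum_{i=1}^r z_{it}\,c_ib_i\qquad\text{for all }t\in[0,d-1],
\end{equation}
with $z_{it}\in\F$, $c_i\in\F^{p\times1}$ and $b_i\in\F^{1\times m}$. The rank of a tensor of higher order is defined in the same way, with one vector factor for each dimension. Over $\R$ or $\C$, the \emph{border rank} of $M$ is the least $r$ such that $M$ is a limit of tensors of rank at most $r$.

\subsection{Polynomial equations}
The problem $\Poly(\E,\F)$ asks whether finitely many given polynomials over $\E$ have a common zero over $\F$. By introducing new unknowns for products, every instance is transformed in polynomial time into a \emph{quadratic system}
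\begin{equation}\label{e:quad}
\sum_{a=0}^s\sum_{b=0}^s f_{jab}\,x_ax_b=0\quad\text{for }j\in[1,e],\qquad x_0=1,
\end{equation}
in unknowns $x_1,\dots,x_s$, where $s,e\geq1$.

The problem is NP-hard for every $\F$, because the equations $x_a^2=x_a$ and one cubic equation per clause express 3-satisfiability. It is in NP if $\E=\F$ is finite, and $\Poly(\Q,\R)$ is complete for the class $\exists\R$ \cite{SS17}. All reductions in this paper are polynomial-time many-one reductions.

\section{Problem formulation}\label{s:problem}

Let $\Rank_d(\E,\F)$ be the problem of deciding, for a tensor $M$ with $d$ slices over $\E$ and an integer $r$, whether $\rank_\F M\leq r$. The size of the slices is part of the input, but $d$ is not. We may assume $r\leq dpm$, so \eqref{e:decomp} is a polynomial system of polynomial size. Hence $\Rank_d(\E,\F)$ reduces to $\Poly(\E,\F)$.

\begin{problem}
Determine the complexity of $\Rank_d(\E,\F)$ for fixed $d\geq3$.
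\end{problem}

\subsection{Explaining systems}
A \emph{system with $n$ states} is a triple $(\hat A,\hat B,\hat C)\in\F^{n\times n}\times\F^{n\times m}\times\F^{p\times n}$. It \emph{explains} $M=(M_0,M_1,M_2)$ if
\[
M_t=\hat C\hat A^t\hat B\qquad\text{for }t\in[0,2].
\]
For nonsingular $T$, the system $(T\hat AT^{-1},T\hat B,\hat CT^{-1})$ is \emph{isomorphic} to $(\hat A,\hat B,\hat C)$ and explains the same data.

If $\hat A$ is diagonalizable over $\F$ with eigenvalues $\theta_1,\dots,\theta_n$, then passing to an eigenvector basis gives
\begin{equation}\label{e:modal}
M_t=\sum_{i=1}^n\theta_i^t\,c_ib_i\qquad\text{for }t\in[0,2],
\end{equation}
and so $\rank_\F M\leq n$. For arbitrary $M$, optimal decompositions need not have this special form.

\subsection{Two relevant results}
The following results mark the two ends of what was known. Neither is needed for the proof of our main theorem.

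\begin{proposition}[\cite{Grigoriev,JaJa}]\label{p:pencil}
$\Rank_2(\Q,\C)$ can be solved in polynomial time.
\end{proposition}

\begin{proposition}[\cite{Shitov,SS18}]
If the number of slices is part of the input, then deciding tensor rank over $\F$ is polynomial-time equivalent to solving polynomial equations over $\F$.
\end{proposition}

\section{Main results}\label{s:main}

\subsection{Data that do not identify the system}
We generate tensors from the following objects.

\begin{definition}\label{d:plant}
A \emph{plant} with $n$ states is a triple $(A,U,W)\in\E^{n\times n}\times\E^{n\times k}\times\E^{h\times n}$. It is \emph{admissible} if
\begin{itemize}
\item[(A1)] $WU=0$,
\item[(A2)] $\begin{bmatrix}U&AU&A^2U\end{bmatrix}$ has full column rank, and
\item[(A3)] $\col(W,WA,WA^2,WA^3,WA^4)$ has full row rank.
\end{itemize}
\end{definition}

Conditions (A2) and (A3) are lower bounds on lags: every controllability index of $(A,U)$ is at least three, and every observability index of $(W,A)$ is at least five.

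Given an admissible plant, choose $C\in\E^{(n-k)\times n}$ and $B\in\E^{n\times(n-h)}$ with
\begin{equation}\label{e:BC}
\ker C=\im U\qquad\text{and}\qquad\im B=\ker W.
\end{equation}
Then $C$ has full row rank and $B$ has full column rank. We call
\begin{equation}\label{e:data}
M=(CB,\;CAB,\;CA^2B)
\end{equation}
the \emph{data of the plant}. For $Y\in\F^{k\times h}$ we write
\[
A_Y:=A+UYW.
\]

\begin{theorem}\label{t:family}
Let $M$ be the data of an admissible plant with $n$ states. Every system that explains $M$ has at least $n$ states. A system with $n$ states explains $M$ if and only if it is isomorphic to $(A_Y,B,C)$ for some $Y\in\F^{k\times h}$.
\end{theorem}

The proof is in Section~\ref{s:family}.

\subsection{The rank of the data}
For these data, every decomposition with $n$ terms has the form \eqref{e:modal} up to scaling. This leads to our second intermediate result, proved in Section~\ref{s:decomp}.

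\begin{theorem}\label{t:rank}
Let $M$ be the data of an admissible plant with $n$ states. Then $\rank_\F M\geq n$. Equality holds if and only if $A_Y$ is diagonalizable over $\F$ for some $Y\in\F^{k\times h}$.
\end{theorem}

\subsection{Encoding polynomial equations}
The third intermediate result, proved in Section~\ref{s:encode}, shows that the last condition can express any quadratic system.

\begin{theorem}\label{t:encode}
Suppose that $\E$ has at least twelve elements. From a system \eqref{e:quad} over $\E$ one can construct an admissible plant with
\[
k=h=2(s+1)^2\qquad\text{and}\qquad n=16(s+1)^2-s+e+1
\]
such that the following are equivalent for every field $\F\supseteq\E$:
\begin{itemize}
\item[(a)] The system \eqref{e:quad} has a solution over $\F$.
\item[(b)] $A_Y$ is diagonalizable over $\F$ for some $Y\in\F^{k\times h}$.
\end{itemize}
Each entry of $A$, $U$ and $W$ is either a coefficient $f_{jab}$ or belongs to a finite subset of $\E$ that does not depend on the system.
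\end{theorem}

\subsection{The complexity of tensor rank with three slices}
Our main result combines Theorems~\ref{t:rank} and~\ref{t:encode}.

\begin{theorem}\label{t:main}
Suppose that $\E$ has at least twelve elements.
\begin{itemize}
\item[(a)] From a system \eqref{e:quad} over $\E$ one can compute, with polynomially many operations in $\E$, a $p\times p\times3$ tensor $M$ over $\E$ and an integer $n$ with the following property. For every field $\F\supseteq\E$ we have $\rank_\F M\geq n$, with equality if and only if \eqref{e:quad} has a solution over $\F$.
\item[(b)] If $\E$ is $\Q$ or finite, then $\Rank_3(\E,\F)$ and $\Poly(\E,\F)$ are polynomial-time equivalent.
\end{itemize}
\end{theorem}

The facts on $\Poly$ recalled in Section~\ref{s:notation} now give the following.

\begin{corollary}\label{c:fields}
For rational tensors with three slices, the rank problem is NP-hard over each of $\Q$, $\R$ and $\C$. Over $\R$ it is $\exists\R$-complete, and over $\Q$ it is polynomial-time equivalent to Hilbert's tenth problem for $\Q$. Over each finite field with at least thirteen elements, the rank problem for three slices is NP-complete.
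\end{corollary}

\begin{corollary}\label{c:formats}
Let $\E$ be $\Q$ or a finite field with at least thirteen elements, and fix positive integers $d_1,\dots,d_q$. If $d_1\cdots d_q\geq3$, then the rank problem over $\F$ for tensors of format $p\times m\times d_1\times\dots\times d_q$ is polynomial-time equivalent to $\Poly(\E,\F)$. If $d_1\cdots d_q\leq2$, $\E=\Q$ and $\F=\C$, it can be solved in polynomial time.
\end{corollary}

Theorem~\ref{t:main} and Corollary~\ref{c:formats} are proved in Section~\ref{s:mainproof}. We add some remarks on their scope.

\begin{remark}\label{r:border}
Let $\E=\Q$ and let $\F$ be $\R$ or $\C$. Every tensor that we construct has border rank exactly $n$, whether or not \eqref{e:quad} is solvable (see Section~\ref{s:mainproof}). It is therefore NP-hard to decide whether the rank of a tensor with three slices equals its border rank, even if the latter is given.
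\end{remark}

\begin{remark}
Hardness persists when the rank in question is barely larger than the size of the slices. Replace the plant by $\diag(A,0)$, $\col(U,0)$ and $\begin{bmatrix}W&0\end{bmatrix}$. This preserves admissibility and statement (b) of Theorem~\ref{t:encode}, and it increases $n$ and $p$ by the same amount. So for every fixed $\varepsilon>0$ we may assume $n\leq(1+\varepsilon)p$.
\end{remark}

\begin{remark}
The minimal order of an explaining system is given by ranks of Hankel matrices \cite{Kalman,Tether,CR}. By Theorems~\ref{t:family} and~\ref{t:encode}, deciding whether this order can be attained with a \emph{diagonal} state matrix is as hard as $\Poly(\E,\F)$, already for three samples of the impulse response.
\end{remark}

\section{Illustrative example}\label{s:example}

Let $\E=\Q$, $n=8$ and $k=h=1$. Write $\mathbf 1_j$ for the column of $j$ ones. Let $\Delta$ be the $3\times5$ matrix whose only possibly nonzero entries are $\Delta_{11}=\delta_1$ and $\Delta_{22}=\delta_2$, and take
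\[
A=\begin{bmatrix}\diag(1,2,3)&-\Delta\\0&\diag(1,2,4,5,6)\end{bmatrix},\qquad
U=\begin{bmatrix}\mathbf 1_3\\0\end{bmatrix},\qquad
W=\begin{bmatrix}0&\mathbf 1_5^\top\end{bmatrix}.
\]
Clearly $WU=0$, and (A2) and (A3) follow from Vandermonde determinants. With
\[
C=\diag\left(\begin{bmatrix}I_2&-\mathbf 1_2\end{bmatrix},I_5\right)\qquad\text{and}\qquad
B=\diag\left(I_3,\col(I_4,-\mathbf 1_4^\top)\right),
\]
the data form the $7\times7\times3$ tensor
\[
M_t=\begin{bmatrix}
1&0&-3^t&-t\delta_1&0&0&0\\
0&2^t&-3^t&0&-t2^{t-1}\delta_2&0&0\\
0&0&0&1&0&0&0\\
0&0&0&0&2^t&0&0\\
0&0&0&0&0&4^t&0\\
0&0&0&0&0&0&5^t\\
0&0&0&-6^t&-6^t&-6^t&-6^t
\end{bmatrix},\qquad t\in[0,2].
\]
The matrix $A_Y$ arises from $A$ by adding the scalar $Y$ to every entry of the upper right block. Its repeated eigenvalues are $1$ and $2$. The eigenvalue $l\in\{1,2\}$ has a Jordan block of size two unless $Y=\delta_l$. Each repeated eigenvalue thus imposes one equation on $Y$, and Theorem~\ref{t:rank} shows that $\rank_\F M=8$ if and only if $\delta_1=\delta_2$.

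If $\delta_1\neq\delta_2$, the choice $Y=\delta_1$ leaves a single Jordan block of size two. That block costs three terms, so the rank is $9$. In Section~\ref{s:encode} we use the same mechanism with five matrix equations, one of which is quadratic.

\section{Explaining systems of minimal order}\label{s:family}

In this section and the next, $(A,U,W)$ is an admissible plant with $n$ states and data $M$.

\subsection{The data Hankel matrix}
Define $\Omega:=\col(C,CA)$ and $\Gamma:=\begin{bmatrix}B&AB\end{bmatrix}$. Then
\begin{equation}\label{e:H}
H:=\begin{bmatrix}M_0&M_1\\M_1&M_2\end{bmatrix}=\Omega\Gamma.
\end{equation}

\begin{lemma}\label{l:H}
The matrices $\Omega$, $\Gamma$ and $H$ have rank $n$.
\end{lemma}

\begin{proof}
Suppose that $\Omega x=0$. By \eqref{e:BC}, $x=U\alpha$ and $AU\alpha\in\im U$, so (A2) gives $\alpha=0$. Suppose that $\xi\Gamma=0$. By \eqref{e:BC}, $\xi=\beta W$ and $\beta WA\in\rsp W$, so (A3) gives $\beta=0$. Thus $\Omega$ is injective and $\Gamma$ is surjective, and $H$ has rank $n$.
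\end{proof}

\subsection{Proof of Theorem~\ref{t:family}}
Since $CU=0$ and $WB=0$, we have $CA_Y=CA$ and $A_YB=AB$. Hence $CA_YB=M_1$ and $CA_Y^2B=(CA)(AB)=M_2$. So $(A_Y,B,C)$ explains $M$, as does every system isomorphic to it.

Conversely, let $(\hat A,\hat B,\hat C)$ explain $M$. Then
\[
H=\col(\hat C,\hat C\hat A)\begin{bmatrix}\hat B&\hat A\hat B\end{bmatrix}.
\]
By Lemma~\ref{l:H} this system has at least $n$ states. If it has exactly $n$, comparison with \eqref{e:H} gives a nonsingular $T$ with
\[
\hat C=CT,\qquad\hat C\hat A=CAT,\qquad T\hat B=B,\qquad T\hat A\hat B=AB.
\]
The matrix $D:=T\hat AT^{-1}-A$ therefore satisfies $CD=0$ and $DB=0$. The first identity gives $D=UD'$ for some $D'$. As $U$ is injective, the second gives $D'B=0$, so $D'=YW$ for some $Y$. Thus $(T\hat AT^{-1},T\hat B,\hat CT^{-1})=(A_Y,B,C)$.\hfill$\square$

\section{From a decomposition to an explaining system}\label{s:decomp}

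\subsection{A skew arrangement of the data}
Besides $H$, we use Strassen's matrix
\[
K(M):=\begin{bmatrix}0&M_2&-M_1\\-M_2&0&M_0\\M_1&-M_0&0\end{bmatrix}.
\]
For $j\in[1,4]$, let
\[
\V_j:=\ker\col(W,WA,\dots,WA^{j-1}).
\]
By (A3), $\dim\V_j=n-jh$. Since $\V_1=\im B$ and $B$ is injective, each $x\in\V_1$ equals $B\overline x$ for a unique vector $\overline x$.

\begin{lemma}\label{l:K}
We have $\ker K(M)=\{\col(\overline x,\overline{Ax},\overline{A^2x}):x\in\V_3\}$ and $\rank K(M)=2n$.
\end{lemma}

\begin{proof}
For $v=\col(v_0,v_1,v_2)$, put $r_0:=Bv_1-ABv_0$ and $r_1:=Bv_2-ABv_1$. Substituting \eqref{e:data} gives
\[
K(M)v=\col\bigl(-CAr_1,\;C(r_1+Ar_0),\;-Cr_0\bigr).
\]
Suppose that this vanishes. The last two blocks give $r_0=U\alpha$ and $r_1=U\beta-AU\alpha$ for some $\alpha,\beta$. The first block gives $AU\beta-A^2U\alpha\in\im U$, so $\alpha=\beta=0$ by (A2).

Hence $K(M)v=0$ if and only if $r_0=r_1=0$. With $x=Bv_0$, this says that $Bv_1=Ax$ and $Bv_2=A^2x$, which is the stated description of the kernel. The kernel has dimension $n-3h$ and $K(M)$ has $3(n-h)$ columns, so the rank is $2n$.
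\end{proof}

The next lemma uses the full strength of (A3).

\begin{lemma}\label{l:span}
$\V_1=\V_4+A\V_4+A^2\V_4+A^3\V_4$.
\end{lemma}

\begin{proof}
It suffices to show that $\V_j=\V_{j+1}+A\V_{j+1}$ for $j\in[1,3]$. The right side is contained in the left by definition. Let $x\in\V_j$. Since $j+1\leq4$, (A3) provides $x'$ with
\[
WA^tx'=0\quad\text{for }t\in[0,j],\qquad WA^{j+1}x'=WA^jx.
\]
Then both $x'$ and $x-Ax'$ belong to $\V_{j+1}$.
\end{proof}

\subsection{The terms of a shortest decomposition}

\begin{lemma}\label{l:conic}
In every decomposition \eqref{e:decomp} of $M$ we have $r\geq n$. If $r=n$, then for each $i$ the vector $z_i:=\col(z_{i0},z_{i1},z_{i2})$ is nonzero and satisfies $z_{i0}z_{i2}=z_{i1}^2$.
\end{lemma}

\begin{proof}
By linearity, $K(M)=\sum_{i=1}^rK_i$, where
\[
K_i:=Z_i\otimes(c_ib_i),\qquad
Z_i:=\begin{bmatrix}0&z_{i2}&-z_{i1}\\-z_{i2}&0&z_{i0}\\z_{i1}&-z_{i0}&0\end{bmatrix}.
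\]
If $z_i\neq0$, then $Z_i$ has rank two and its kernel is spanned by $z_i$. Thus $\rank K_i\leq2$, and Lemma~\ref{l:K} gives $r\geq n$.

Let $r=n$. The space $\rsp K(M)$ has dimension $2n$ and is contained in $\sum_i\rsp K_i$, which has dimension at most $2n$. So the two spaces coincide, and every $K_i$ has rank two. It follows that $z_i$, $c_i$ and $b_i$ are nonzero and that $\ker K(M)\subseteq\ker K_i$. By Lemma~\ref{l:K}, this inclusion means that
\begin{equation}\label{e:prop}
\col\bigl(b_i\overline x,\;b_i\overline{Ax},\;b_i\overline{A^2x}\bigr)\in\F z_i\qquad\text{for all }x\in\V_3.
\end{equation}

Suppose that $z_{i0}z_{i2}\neq z_{i1}^2$ for some $i$. Let $x\in\V_4$ and put $a_t:=b_i\overline{A^tx}$ for $t\in[0,3]$. Both $x$ and $Ax$ lie in $\V_3$, so \eqref{e:prop} gives scalars $\varphi,\psi$ with
\[
\col(a_0,a_1,a_2)=\varphi z_i,\qquad\col(a_1,a_2,a_3)=\psi z_i.
\]
Comparing the two expressions for $a_1$ and for $a_2$ yields
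\[
\varphi z_{i1}=\psi z_{i0},\qquad\varphi z_{i2}=\psi z_{i1}.
\]
This linear system in $(\varphi,\psi)$ has determinant $z_{i0}z_{i2}-z_{i1}^2\neq0$. Hence $\varphi=\psi=0$ and all $a_t$ vanish. By Lemma~\ref{l:span}, $b_i\overline x=0$ for every $x\in\V_1$. Thus $b_i=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:rank}}
The lower bound is part of Lemma~\ref{l:conic}. If some $A_Y$ is diagonalizable over $\F$, then Theorem~\ref{t:family} and \eqref{e:modal} give $\rank_\F M\leq n$.

Conversely, take a decomposition with $n$ terms. By Lemma~\ref{l:conic}, after rescaling $c_i$ we may assume that each $z_i$ is either $\col(1,\theta_i,\theta_i^2)$ with $\theta_i\in\F$, or $\col(0,0,1)$. Collect the terms of the first kind in $\hat C$, $\hat B$ and $\Theta=\diag(\theta_i)$, and those of the second kind in $C_\infty$ and $B_\infty$. Then
\[
H=\begin{bmatrix}\hat C&0\\\hat C\Theta&C_\infty\end{bmatrix}
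\begin{bmatrix}\hat B&\Theta\hat B\\0&B_\infty\end{bmatrix},
\]
with inner dimension $n$. By Lemma~\ref{l:H}, the two factors equal $\Omega T$ and $T^{-1}\Gamma$ for a nonsingular $T$.

Suppose that there is a term of the second kind. Let $x$ be the corresponding column of $T$ and $\xi$ the corresponding row of $T^{-1}$, so that $\xi x=1$. The zero blocks above show that $Cx=0$ and $\xi B=0$. Hence $x\in\im U$ and $\xi\in\rsp W$. Now (A1) gives $\xi x=0$, a contradiction.

All terms are therefore of the first kind, and $(\Theta,\hat B,\hat C)$ is a system with $n$ states that explains $M$. By Theorem~\ref{t:family}, the diagonal matrix $\Theta$ is similar over $\F$ to some $A_Y$.\hfill$\square$

\section{From polynomial equations to a plant}\label{s:encode}

We first rewrite \eqref{e:quad} as five conditions on a matrix $Y$. We then build a plant that enforces each condition at one eigenvalue.

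Fix twelve distinct elements
\[
\lambda_1,\dots,\lambda_5,\qquad\mu_1,\dots,\mu_5,\qquad\nu_1,\nu_2
\]
of $\E$, and define
\[
g(\theta):=\kappa\,\frac{(\theta-\lambda_1)(\theta-\lambda_2)(\theta-\lambda_3)}{(\theta-\mu_1)\cdots(\theta-\mu_5)}
=\sum_{j=1}^5\frac{\gamma_j}{\theta-\mu_j},
\]
where $\kappa\neq0$ is chosen so that $g(\lambda_5)=1$. The numerator and denominator are coprime and their degrees differ by two. Hence
\begin{equation}\label{e:gamma}
\gamma_j\neq0\quad\text{for all }j,\qquad\gamma_1+\dots+\gamma_5=0.
\end{equation}

\subsection{Five tests}
Let $N:=(s+1)^2$ and let $\epsilon_0,\dots,\epsilon_{N-1}$ be the standard basis of $\F^N$. Each index in $[0,N-1]$ is uniquely of the form $a+(s+1)b$ with $a,b\in[0,s]$. We use four matrices:
\begin{itemize}
\item the shift $S$, with $S\epsilon_i=\epsilon_{i+1}$ for $i<N-1$ and $S\epsilon_{N-1}=0$;
\item the permutation $\Pi$, with $\Pi\epsilon_{a+(s+1)b}=\epsilon_{b+(s+1)a}$;
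\item the $(N-s)\times N$ matrix $L:=\col(\epsilon_0^\top,\epsilon_{s+1}^\top,\epsilon_{s+2}^\top,\dots,\epsilon_{N-1}^\top)$;
\item the $e\times N$ matrix $\Phi$ with entry $f_{jab}$ in row $j$ and column $a+(s+1)b$.
\end{itemize}
For $X=\sum_{a=0}^sx_aS^a$ we have $\Pi X\epsilon_0=\sum_{b=0}^sx_b\epsilon_{(s+1)b}$, and therefore
\begin{equation}\label{e:products}
X\Pi X\epsilon_0=\sum_{a=0}^s\sum_{b=0}^sx_ax_b\,\epsilon_{a+(s+1)b}.
\end{equation}
So the entries of $\Phi X\Pi X\epsilon_0$ are the left sides of \eqref{e:quad}.

We split vectors of $\F^{2N}$ into halves, as in $u=\col(u',u'')$. Define $P_l$, $Q_l$ and $R_l$ by the following table, where $I=I_N$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
l&P_l&Q_l&R_l\\\hline
1&\col(I,0)&\begin{bmatrix}0&I\end{bmatrix}&0\\
2&\col(I,I)&\begin{bmatrix}-I&I\end{bmatrix}&0\\
3&\col(I,S)&\begin{bmatrix}-S&I\end{bmatrix}&0\\
4&\col(0,I)&\begin{bmatrix}I&0\end{bmatrix}&0\\
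5&\col(\epsilon_0,0)&\diag(L,\Phi)&\col(1,0,\dots,0)
\end{array}
\]
We say that $Y\in\F^{2N\times2N}$ \emph{passes test $l$} if for every vector $\xi$ of the appropriate size there is $u\in\F^{2N}$ with
\begin{equation}\label{e:test}
u=Y\bigl(P_l\xi+g(\lambda_l)\col(0,\Pi u')\bigr)\qquad\text{and}\qquad Q_lu=R_l\xi.
\end{equation}

\begin{lemma}\label{l:tests}
The matrix $Y$ passes all five tests if and only if $Y=\diag(X,X)$ with $X=\sum_{a=0}^sx_aS^a$, where $x_0=1$ and $(x_1,\dots,x_s)$ solves \eqref{e:quad}.
\end{lemma}

\begin{proof}
Partition $Y$ into $N\times N$ blocks $Y_{ij}$. For $l\in[1,3]$ we have $g(\lambda_l)=0$, so test $l$ says that $Q_lYP_l=0$. In test~4 the second equation of \eqref{e:test} is $u'=0$. The term with $g$ then disappears, so this test says that $Q_4YP_4=0$.

Tests 1 and 4 thus state that $Y_{21}=0$ and $Y_{12}=0$. Given these, test~2 states that $Y_{11}=Y_{22}=:X$, and test~3 then states that $XS=SX$. The last identity holds if and only if $X=\sum_{i=0}^{N-1}x_iS^i$, where the $x_i$ are the entries of $X\epsilon_0$.

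For such $Y$, consider test~5. Here $\xi$ is a scalar, and by linearity we may take $\xi=1$. Since $g(\lambda_5)=1$, the first equation of \eqref{e:test} has the unique solution
\[
u'=X\epsilon_0,\qquad u''=X\Pi X\epsilon_0.
\]
The rows of $Q_5u=R_5$ that involve $L$ say that $x_0=1$ and $x_i=0$ for $i>s$. By \eqref{e:products}, the remaining rows are then the equations \eqref{e:quad}.
\end{proof}

\subsection{The plant}
The state consists of three groups of blocks, in this order:
\begin{itemize}
\item \emph{sinks} $\sigma_1,\dots,\sigma_5$, where $\sigma_l$ has as many entries as $Q_l$ has rows;
\item \emph{relays} $\omega_1,\dots,\omega_5\in\F^N$;
\item \emph{sources} $\xi_1,\dots,\xi_5$ and $\eta_1,\eta_2\in\F^N$, where $\xi_l$ has as many entries as $P_l$ has columns.
\end{itemize}
The groups have dimensions $5N-s+e$, $5N$ and $6N+1$, so $n=16N-s+e+1$. With $u,y\in\F^{2N}$, we define $(A,U,W)$ by writing $x^+=Ax+Uu$ and $y=Wx$ as
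\begin{subequations}\label{e:plant}
\begin{align}
\sigma_l^+&=\lambda_l\sigma_l+Q_lu-R_l\xi_l,&&l\in[1,5],\label{e:sink}\\
\omega_j^+&=\mu_j\omega_j+u',&&j\in[1,5],\label{e:relay}\\
\xi_l^+&=\lambda_l\xi_l,&&l\in[1,5],\label{e:source}\\
\eta_i^+&=\nu_i\eta_i,&&i\in[1,2],\label{e:eta}\\
y&=\sum_{l=1}^5P_l\xi_l+\col\Bigl(\eta_1+\eta_2,\ \Pi\sum_{j=1}^5\gamma_j\omega_j\Bigr).\label{e:out}
\end{align}
\end{subequations}
The map $x\mapsto A_Yx$ is obtained by setting $u=Yy$. The blocks $\eta_1$ and $\eta_2$ take no part in the tests. They are attached only to lengthen the lags, so that (A3) holds.

\begin{lemma}\label{l:admissible}
The plant \eqref{e:plant} is admissible.
\end{lemma}

\begin{proof}
The input enters only sinks and relays, and $y$ does not depend on the sinks. Hence $WUu=\col(0,\Pi\sum_j\gamma_ju')$, which is zero by \eqref{e:gamma}. This proves (A1).

To prove (A2), suppose that $\sum_{t=0}^2A^tU\alpha_t=0$, and put $\alpha(\theta):=\sum_t\alpha_t\theta^t$, with halves $\alpha'$ and $\alpha''$. The vectors in $\im U$ have zero source components. On states with zero source components, $A$ multiplies each block by its scalar $\lambda_l$ or $\mu_j$. The relay blocks therefore give $\alpha'(\mu_j)=0$ for all $j$, so $\alpha'=0$. The first three sinks give
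\[
0=Q_l\alpha(\lambda_l)=\alpha''(\lambda_l)\qquad\text{for }l\in[1,3].
\]
As $\alpha''$ has degree at most two, it is zero.

To prove (A3), suppose that $\sum_{t=0}^4\beta_tWA^t=0$, and put $\beta(\theta):=\sum_t\beta_t\theta^t$, a row vector with halves $\beta'$ and $\beta''$. The matrix $W$ vanishes on the sinks, and for $u=0$ every other block evolves by multiplication with its scalar. The relay blocks therefore give $\gamma_j\beta''(\mu_j)\Pi=0$ for $j\in[1,5]$. Since $\gamma_j\neq0$, $\Pi$ is invertible and $\beta''$ has degree at most four, $\beta''=0$. The sources $\xi_1,\xi_2,\xi_3,\eta_1,\eta_2$ now show that $\beta'$ vanishes at $\lambda_1,\lambda_2,\lambda_3,\nu_1,\nu_2$. Hence $\beta'=0$.
\end{proof}

\begin{lemma}\label{l:diag}
The matrix $A_Y$ is diagonalizable over $\F$ if and only if $Y$ passes all five tests.
\end{lemma}

\begin{proof}
Suppose that $A_Y$ is diagonalizable over $\F$, and fix $l$ and $\xi$. Take any state whose block $\xi_l$ equals $\xi$, and split it along the eigenspaces of $A_Y$. By \eqref{e:source}, an eigenvector for an eigenvalue other than $\lambda_l$ has $\xi_l=0$. Hence there is a state $x$ with
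\[
A_Yx=\lambda_lx\qquad\text{and}\qquad\xi_l=\xi.
\]
Put $y=Wx$ and $u=Yy$. By \eqref{e:source} and \eqref{e:eta}, all other sources of $x$ vanish. By \eqref{e:relay}, $\omega_j=u'/(\lambda_l-\mu_j)$. So \eqref{e:out} becomes
\[
y=P_l\xi+g(\lambda_l)\col(0,\Pi u').
\]
Equation \eqref{e:sink} for the sink $\sigma_l$ gives $Q_lu=R_l\xi$. Thus $Y$ passes test $l$.

Conversely, suppose that $Y$ passes all tests. By Lemma~\ref{l:tests}, $Y=\diag(X,X)$. We extend every standard basis vector of the state space to an eigenvector of $A_Y$, by adding components in earlier groups only. The resulting vectors form a triangular matrix with unit diagonal, so they are a basis.

\emph{Sinks.} A vector supported in $\sigma_l$ is already an eigenvector for $\lambda_l$.

\emph{Relays.} Take a vector supported in $\omega_j$, and let $y$ be its output and $u=Yy$. Then $y'=0$, so $u'=0$. Add the components $\sigma_l=Q_lu/(\mu_j-\lambda_l)$ for $l\in[1,5]$. They do not change $y$, and the result is an eigenvector for $\mu_j$.

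\emph{Sources.} Take a vector supported in one source block, and let $\theta$ be the scalar of that block. Let $v=\col(v',v'')$ be its output. Put
\[
u'=Xv',\qquad\omega_j=\frac{u'}{\theta-\mu_j},\qquad u''=X\bigl(v''+g(\theta)\Pi u'\bigr).
\]
With these relay components we have $y=v+g(\theta)\col(0,\Pi u')$ and $u=Yy$, and \eqref{e:relay} gives $\omega_j^+=\theta\omega_j$.

For each $l$ with $\lambda_l\neq\theta$ we have $\xi_l=0$, and we put $\sigma_l=Q_lu/(\theta-\lambda_l)$. If $\lambda_l=\theta$, then $v=P_l\xi_l$ and $u$ is the unique solution of the first equation in \eqref{e:test} for $\xi=\xi_l$. Since $Y$ passes test $l$, we have $Q_lu=R_l\xi_l$, and we put $\sigma_l=0$. In both cases \eqref{e:sink} gives $\sigma_l^+=\theta\sigma_l$. We have obtained an eigenvector for $\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:encode}}
The plant \eqref{e:plant} is defined over $\E$, has the stated dimensions, and is admissible by Lemma~\ref{l:admissible}. Its entries are the coefficients $f_{jab}$, the twelve fixed elements, the $\gamma_j$, and $0,\pm1$. Lemmas~\ref{l:tests} and~\ref{l:diag} hold over every $\F\supseteq\E$, and together they give the equivalence of (a) and (b).\hfill$\square$

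\subsection{Proof of Theorem~\ref{t:main} and its consequences}\label{s:mainproof}
Construct the plant of Theorem~\ref{t:encode}, compute $B$ and $C$ in \eqref{e:BC} by Gaussian elimination, and form the data \eqref{e:data}. This takes polynomially many operations in $\E$, and the slices are square of size $p=n-2N$. Theorems~\ref{t:rank} and~\ref{t:encode} give statement (a).

Over $\Q$ or a finite field these computations take polynomial time, so $\Poly(\E,\F)$ reduces to $\Rank_3(\E,\F)$. The opposite reduction was noted in Section~\ref{s:problem}. This proves (b).\hfill$\square$

\begin{proof}[Proof of Corollary~\ref{c:formats}]
If $d_1\cdots d_q\leq2$, the tensor has at most two slices and Proposition~\ref{p:pencil} applies. In every format, the rank problem reduces to $\Poly(\E,\F)$ as in Section~\ref{s:problem}.

Let $d_1\cdots d_q\geq3$. Then some $d_i$ is at least three, or two of the $d_i$ equal two. Padding with zeros and inserting dimensions of size one do not change the rank. So it suffices to treat the formats $p\times p\times3$ and $p\times p\times2\times2$, and the first is covered by Theorem~\ref{t:main}.

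For the second, let $\tilde M$ have the slices $\tilde M_{ab}:=M_{a+b}$ for $a,b\in\{0,1\}$. Restricting a decomposition of $\tilde M$ to the slices $00$, $01$ and $11$ gives a decomposition of $M$. Hence $\rank_\F\tilde M\geq\rank_\F M$, which exceeds $n$ if \eqref{e:quad} has no solution. If \eqref{e:quad} has a solution, then $M$ has the form \eqref{e:modal}. So $\tilde M_{ab}=\sum_{i=1}^n\theta_i^a\theta_i^b\,c_ib_i$, and $\rank_\F\tilde M\leq n$.
\end{proof}

\begin{proof}[Proof of the claim in Remark~\ref{r:border}]
The matrix $A$ in \eqref{e:plant} is upper triangular and rational. It is therefore a limit of real triangular matrices $A'$ with distinct diagonal entries. The tensors $(CB,CA'B,CA'^2B)$ have rank at most $n$ and converge to $M$, so the border rank of $M$ is at most $n$.

As in the proof of Lemma~\ref{l:conic}, a tensor $M'$ of rank at most $n-1$ has $\rank K(M')\leq2n-2$, and this inequality is preserved under limits. Since $\rank K(M)=2n$ by Lemma~\ref{l:K}, the border rank of $M$ is $n$.
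\end{proof}

\section{Conclusions}\label{s:conc}

We showed that, over every field with at least twelve elements, tensor rank with three slices is as hard as tensor rank in general (Theorem~\ref{t:main}). The proof identifies the shortest possible decompositions of certain tensors with the diagonalizable systems that explain three samples of an impulse response (Theorem~\ref{t:rank}).

Three questions remain open. The construction needs twelve distinct eigenvalues, so it does not cover the fields with at most eleven elements. It separates rank $n$ from rank at least $n+1$, and so does not rule out an approximation scheme for three slices. Finally, our tensors have known border rank, so the argument does not determine the complexity of computing border rank.

\begin{thebibliography}{99}

\bibitem{BCS}
P.~B\"urgisser, M.~Clausen, and M.~A. Shokrollahi, \emph{Algebraic Complexity Theory}. Springer, 1997.

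\bibitem{Grigoriev}
D.~Yu. Grigoriev, ``Multiplicative complexity of a pair of bilinear forms and of the polynomial multiplication,'' in \emph{Mathematical Foundations of Computer Science}, LNCS 64, 1978, pp.~250--256.

\bibitem{JaJa}
J.~Ja'Ja', ``Optimal evaluation of pairs of bilinear forms,'' \emph{SIAM Journal on Computing}, vol.~8, pp.~443--462, 1979.

\bibitem{Hastad}
J.~H{\aa}stad, ``Tensor rank is NP-complete,'' \emph{Journal of Algorithms}, vol.~11, pp.~644--654, 1990.

\bibitem{HillarLim}
C.~J. Hillar and L.-H. Lim, ``Most tensor problems are NP-hard,'' \emph{Journal of the ACM}, vol.~60, no.~6, art.~45, 2013.

\bibitem{Shitov}
Y.~Shitov, ``How hard is the tensor rank?'' arXiv:1611.01559, 2016.

\bibitem{SS18}
M.~Schaefer and D.~\v{S}tefankovi\v{c}, ``The complexity of tensor rank,'' \emph{Theory of Computing Systems}, vol.~62, pp.~1161--1174, 2018.

\bibitem{Swernofsky}
J.~Swernofsky, ``Tensor rank is hard to approximate,'' in \emph{APPROX/RANDOM}, 2018.

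\bibitem{Strassen}
V.~Strassen, ``Rank and optimal computation of generic tensors,'' \emph{Linear Algebra and its Applications}, vol.~52/53, pp.~645--685, 1983.

\bibitem{Koiran}
P.~Koiran, ``An efficient uniqueness theorem for overcomplete tensor decomposition,'' in \emph{ACM-SIAM Symposium on Discrete Algorithms}, 2025.

\bibitem{CR}
M.~K. Camlibel and P.~Rapisarda, ``Beyond the fundamental lemma: from finite time series to linear system,'' arXiv preprint, May 2024.

\bibitem{Kalman}
R.~E. Kalman, ``On minimal partial realizations of a linear input/output map,'' in \emph{Aspects of Network and System Theory}. Holt, Rinehart and Winston, 1971.

\bibitem{Tether}
A.~J. Tether, ``Construction of minimal linear state-variable models from finite input-output data,'' \emph{IEEE Transactions on Automatic Control}, vol.~15, pp.~427--436, 1970.

\bibitem{Ottaviani}
G.~Ottaviani, ``Symplectic bundles on the plane, secant varieties and L\"uroth quartics revisited,'' \emph{Quaderni di Matematica}, vol.~21, 2007.

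\bibitem{OO}
L.~Oeding and G.~Ottaviani, ``Eigenvectors of tensors and algorithms for Waring decomposition,'' \emph{Journal of Symbolic Computation}, vol.~54, pp.~9--35, 2013.

\bibitem{KMW}
P.~K. Kothari, A.~Moitra, and A.~S. Wein, ``Overcomplete tensor decomposition via Koszul--Young flattenings,'' arXiv preprint, 2024.

\bibitem{GP}
I.~M. Gelfand and V.~A. Ponomarev, ``Problems of linear algebra and classification of quadruples of subspaces in a finite-dimensional vector space,'' in \emph{Hilbert Space Operators and Operator Algebras}. North-Holland, 1972.

\bibitem{Francis}
B.~A. Francis, ``The linear multivariable regulator problem,'' \emph{SIAM Journal on Control and Optimization}, vol.~15, pp.~486--505, 1977.

\bibitem{Fu}
M.~Fu, ``Pole placement via static output feedback is NP-hard,'' \emph{IEEE Transactions on Automatic Control}, vol.~49, pp.~855--857, 2004.

\bibitem{SS17}
M.~Schaefer and D.~\v{S}tefankovi\v{c}, ``Fixed points, Nash equilibria, and the existential theory of the reals,'' \emph{Theory of Computing Systems}, vol.~60, pp.~172--193, 2017.

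\end{thebibliography}

\end{document}
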